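\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Sq}{\mathbb S}
\newcommand{\KK}{\mathfrak K}
\newcommand{\rr}{\mathfrak r}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathsf D}
\newcommand{\ep}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\len}{\operatorname{len}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Leb}{\operatorname{Leb}}

\title{Critical and supercritical exponential metrics\\ for log-correlated Gaussian fields in every dimension}
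\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a random metric associated to the exponential of a log-correlated Gaussian field on $\R^d$, for every $d\ge2$ and every parameter $\xi$ whose distance exponent $Q(\xi)$ is positive. The metric is an almost sure subsequential limit of Liouville first passage percolation. For $d\geq 3$, tightness was known only in the subcritical phase $Q>\sqrt{2d}$, by work of Ding, Gwynne and Zhuang (2023), who left the critical and supercritical phases open. We show that the limits are complete, have geodesics and obey Weyl scaling, and that for $Q<\sqrt{2d}$ they have a dense set of singular points. The condition $Q>0$ is sharp: when it fails, no normalization keeps both point-to-point and set-to-set distances of order one. We also prove that the set-to-set distance exponent $\wt Q$ exists for all $\xi>0$ and that $Q=\max\{\wt Q,0\}$.
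\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the random geometry obtained by weighting lengths in $\R^d$ by $e^{\xi h}$, where $h$ is a log-correlated Gaussian field and $\xi>0$. In the plane this is the metric of \emph{Liouville quantum gravity} (LQG). Since $h$ is only a distribution, the metric has to be defined as a limit of regularized metrics. We use the regularization of~\cite{DGZ23}.

Fix $d\ge2$ and a smooth, radially symmetric function $\KK:\R^d\to[0,\infty)$ which is supported in $[-\rr,\rr]^d$ and satisfies $\int\KK^2=1$. Let $W$ be a white noise on $\R^d\times(0,\infty)$. For integers $0\le m\le n$, define the smooth Gaussian field
\[
h_{m,n}(x):=\int_{\R^d}\int_{2^{-n}}^{2^{-m}}\KK\Big(\frac{y-x}{t}\Big)\,t^{-\frac{d+1}{2}}\,W(dy,dt),\qquad h_n:=h_{0,n}.
\]
Then $\Var h_n(x)=n\log 2$, and $h_n$ converges to a log-correlated field as $n\to\infty$.

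\begin{defn}
\emph{Liouville first passage percolation} (LFPP) with parameter $\xi>0$ is the family of metrics
\begin{equation}\label{eq-lfpp}
D_{m,n}(x,y):=2^n\inf_{P:x\to y}\int_P e^{\xi h_{m,n}}\,ds,\qquad D_n:=D_{0,n},
\end{equation}
where the infimum is over rectifiable paths and $ds$ is Euclidean arc length. We write $D_{m,n}(\cdot,\cdot;U)$ if the paths must stay in $U$. Let $\lambda_n$ be the median of $D_n(0,e_1;(-2,2)^d)$. The \emph{rescaled LFPP metric} is $\DD_n:=\lambda_n^{-1}D_n$.
\end{defn}

The factor $2^n$ in~\eqref{eq-lfpp} is absent from~\cite{DGZ23}. It simplifies scaling relations and cancels in $\DD_n$. By~\cite[Proposition 1.1]{DGZ23}, there is a continuous, nonincreasing function $Q=Q(\xi)$ with
\begin{equation}\label{eq-Q}
\lambda_n=2^{\xi Qn+o(n)},\qquad \xi^{-1}-\sqrt{2d}\le Q\le\xi^{-1}+\sqrt2 .
\end{equation}
The maximum of $h_n$ on a cube is about $\sqrt{2d}\,n\log2$. Accordingly, we call LFPP \emph{subcritical} if $Q>\sqrt{2d}$, \emph{critical} if $Q=\sqrt{2d}$, and \emph{supercritical} if $0<Q<\sqrt{2d}$. By~\eqref{eq-Q}, all three phases occur in every dimension. The earlier work that is closest to ours falls into three groups.

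\begin{itemize}
\item \emph{The subcritical phase in the plane.} Ding, Dub\'edat, Dunlap and Falconet~\cite{DDDF20} proved tightness in the local uniform topology. Axioms for the subsequential limits were checked in~\cite{DFGPS20}, and Gwynne and Miller~\cite{GM21} showed that the limit is unique.
\item \emph{The critical and supercritical phases in the plane.} Ding and Gwynne~\cite{DG23a} proved tightness in the weaker topology of Definition~\ref{def-lsc} below. Pfeffer~\cite{Pfe21} showed that the limits are determined by the field and satisfy natural axioms, and described their singular points. Uniqueness followed in~\cite{DG23b}.
\item \emph{The subcritical phase in higher dimensions.} Ding, Gwynne and Zhuang~\cite{DGZ23} proved tightness when $Q>\sqrt{2d}$, and Contreras Hip and Zhuang~\cite{CZ25b} checked axioms for the limits. Bounds on the distance exponent appear in~\cite{CZ25a,DGZ24}.
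\end{itemize}

The critical and supercritical phases for $d\ge3$ are left as an open problem in~\cite{DGZ23} (see Remark 1.3 there), and a limit resembling the planar one is predicted in~\cite[Section 1.3]{DGZ24}. Neither of the existing methods reaches this case. The planar proofs use Russo--Seymour--Welsh estimates, and the fact that a loop around an annulus meets every path across it. The proof in~\cite{DGZ23} uses upper bounds for the diameters of cubes, and these diameters diverge when $Q<\sqrt{2d}$.

\begin{defn}[{\cite{Bee82,DG23a}}]\label{def-lsc}
Lower semicontinuous functions $f_n:\R^d\times\R^d\to[0,\infty]$ converge to $f$ in the \emph{lower semicontinuous topology} if, for each $(x,y)$, we have $\liminf_n f_n(x_n,y_n)\ge f(x,y)$ for all sequences $(x_n,y_n)\to(x,y)$, and $f_n(x_n,y_n)\to f(x,y)$ for at least one such sequence.
\end{defn}

Our metrics may take the value $\infty$. A point is \emph{singular} if its distance to every other point is infinite.

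\subsection{An exponential metric for \texorpdfstring{$Q>0$}{Q>0}}

Our main result gives tightness and subsequential limits in all three phases.

\begin{thm}\label{thm-main}
Let $d\ge2$ and suppose that $Q(\xi)>0$.
\begin{enumerate}[(a)]
\item Let $U\subset\R^d$ be open and connected, and let $K_1,K_2\subset U$ be disjoint nonempty compact sets (possibly points). Then the laws of $\log\DD_n(K_1,K_2;U)$, $n\geq 0$, are tight.
\item Every sequence of integers tending to infinity has a deterministic subsequence along which $\DD_n$ converges almost surely, in the lower semicontinuous topology, to a metric $D_\infty$ on $\R^d$. Along this subsequence, $\DD_n(x,y)\to D_\infty(x,y)<\infty$ in probability for each fixed $x,y$.
\end{enumerate}
\end{thm}

The convergence takes place on the original probability space, so $D_\infty$ is a function of the white noise. One always has $Q\ge0$, and the remaining case cannot be included.

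\begin{prop}\label{prop-sharp}
If $Q(\xi)=0$, then Theorem~\ref{thm-main}(a) with $U=\R^d$ fails for every choice of deterministic normalizing constants in place of $\lambda_n$.
\end{prop}

The central step of the proof adapts an idea of Pfeffer~\cite[Section 2.4]{Pfe21}: a geodesic cannot spend much of its length near any one point, because it could otherwise be shortened at one of many good scales around that point. Pfeffer applies this to a planar metric that is already known to exist, in order to prove that it is determined by the field. We apply it before tightness is known, with a constant that is not yet under control, and use the outcome to bound that constant. Section~\ref{sec-outline} explains how.

\subsection{Properties of the limiting metrics}

The limits behave like the planar metrics of~\cite{DG23a,Pfe21}. For a continuous function $f$, let $(e^{\xi f}\cdot D_\infty)(x,y)$ be the infimum of $\int e^{\xi f(P(t))}dt$ over paths $P$ from $x$ to $y$ of finite $D_\infty$-length, parametrized by that length. Define the \emph{thickness} of a point by
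\[
\alpha(x):=\limsup_{j\to\infty}\frac{h_j(x)}{j\log2}.
\]

\begin{thm}\label{thm-properties}
The subsequence in Theorem~\ref{thm-main}(b) can be chosen so that the following hold almost surely.
\begin{enumerate}[(a)]
\item The metric $D_\infty$ is complete, and $D_\infty$-bounded sets are Euclidean bounded. Any two nonsingular points are at finite distance and are joined by a geodesic.
\item \emph{(Weyl scaling.)} For every bounded continuous $f$, the metrics obtained from $\DD_n$ by replacing $h_n$ with $h_n+f$ (and keeping $\lambda_n$) converge along the subsequence to $e^{\xi f}\cdot D_\infty$ in the lower semicontinuous topology.
\item The identity map from $(\R^d,D_\infty)$ to Euclidean space is locally H\"older continuous with every exponent below $[\xi(Q+\sqrt{2d})]^{-1}$.
\item Every point with $\alpha(x)>Q$ is singular, and no point with $\alpha(x)<Q$ is singular. The singular set has zero Lebesgue measure. If $Q<\sqrt{2d}$, it is dense and uncountable.
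\end{enumerate}
\end{thm}

We do not prove that the subsequential limit is unique, nor that it induces the Euclidean topology when $Q=\sqrt{2d}$.

\subsection{A relation between the two distance exponents}

In~\cite[Section 1.3]{DGZ24}, the authors introduce a second exponent $\wt Q$ for distances between sets with nonempty interior. They show that, if it exists, it is negative when $d$ and $\xi$ are large. They also point out that for $d\ge3$ its existence is unknown outside the subcritical phase. Our last result settles this for all parameters.

\begin{thm}\label{thm-exponent}
For every $d\ge2$ and $\xi>0$ there is $\wt Q\in\R$ such that, for any disjoint compact sets $K_1,K_2$ with nonempty interiors, $n^{-1}\log_2D_n(K_1,K_2)\to\xi\wt Q$ in probability. Moreover,
\[
Q=\max\{\wt Q,0\}.
\]
\end{thm}

Whether there is a limit under a set-to-set normalization when $\wt Q\le0$ is a separate question (see~\cite[Problem 5.7]{DGZ24}), which we do not address.

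\subsection{Basic notation}

\noindent
We write $|\cdot|$ for the $\ell^\infty$ norm and $|\cdot|_2$ for the Euclidean norm. Diameters and distances refer to $|\cdot|$ unless a metric is named. We set $B_r(x):=x+[-r,r]^d$, $B_r:=B_r(0)$ and $\Sq:=[0,1]^d$. The length of a path $P$ in a metric $D$ is $\len(P;D)$.
\medskip

\noindent
For $j\ge0$, $\CC_j$ is the set of closed cubes with side $2^{-j}$ and vertices in $2^{-j-1}\Z^d$. Such a cube is \emph{dyadic} if its vertices are in $2^{-j}\Z^d$. For a cube $T$, the concentric cube with $a$ times the side length is $aT$. A \emph{$j$-box} is a product of nondegenerate compact intervals with endpoints in $2^{-j}\Z$, and a \emph{box} is a $j$-box for some $j$.
\medskip

\noindent
The $a$-quantile of a random variable $X$ is $\mathsf q_a[X]:=\inf\{t:\PP[X\le t]\ge a\}$, and $\|X\|_q$ is its $L^q$ norm. Constants $c,C>0$ may change from line to line. They may depend on $d,\xi,\KK$ and on the parameters fixed in the statement at hand, but never on $n$.
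\medskip

\noindent
We use the following consequences of the definitions without comment. The law of the family $(h_{m,n})$ is invariant under Euclidean isometries. Fields with disjoint ranges of scales are independent. The restriction of $h_{m,n}$ to a set depends only on the noise within distance $\rr2^{-m}$ of that set. For $k\le m$, the metric $D_{m,n}(2^{-k}\cdot,2^{-k}\cdot)$ has the law of $D_{m-k,n-k}$.

\section{Point-to-point and set-to-set distances are comparable}
\label{sec-compare}

In this section we prove Theorem~\ref{thm-exponent} and the main estimate behind Theorem~\ref{thm-main}. The parameter $\xi>0$ is arbitrary unless stated otherwise.

\subsection{Outline of the proof}
\label{sec-outline}

For a cube $T$, define the \emph{crossing distance} $\chi_{m,n}(T):=D_{m,n}(T,\partial(3T))$, and put $\chi_n:=\chi_{0,n}$. Let $p\in(0,1/4)$ be a small constant, to be fixed in Lemma~\ref{lem-perc}. We compare a low quantile of the crossing distance with a high quantile of the point-to-point distance:
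\[
\ell_n:=\mathsf q_p[\chi_n(\Sq)],\qquad u_n:=\sup_{|y|_2=1}\mathsf q_{1-p}\big[D_n(0,y;(-2,2)^d)\big],
\]
\[
\ol u_n:=\max_{m\le n}u_m,\qquad M_n:=\max_{m\le n}\frac{u_m}{\ell_m}.
\]
Since $\chi_n(\Sq)\le D_n(e_1,2e_1)$, we have $\ell_n\le\lambda_n\le u_n$. In particular $M_n\geq1$.

\begin{prop}\label{prop-M}
If $Q>0$, then $\sup_nM_n<\infty$.
\end{prop}

As in~\cite{DDDF20,DG23a}, we bound a variance in terms of a ratio of quantiles, and then bound the ratio in terms of the variance. The use of point-to-point quantiles in percolation arguments comes from~\cite{DGZ23}.
\medskip

\noindent\textbf{Sections~\ref{sec-cores} and~\ref{sec-exponent}: Cores and the crossing exponent.}
In~\cite[Section 3.1]{Pfe21}, distances are bounded by linking \emph{hashes}, which are unions of four crossings of a square. Hashes at consecutive scales meet because of planarity. We replace a hash by a \emph{core}, a set of small LFPP diameter that fills most of the volume of a cube. Cores at consecutive scales meet because of their volume. We show that any path can be attached to the cores at a cost of order $M_n$ times its own length. We then show that $\ell_n$ has an exponential growth rate.
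\medskip

\noindent\textbf{Section~\ref{sec-geodesics}: Geodesics in small cubes.}
The cores let us carry out Pfeffer's rerouting argument in any dimension. (The time that a planar geodesic spends in a small set is also studied in~\cite{DG23a,DG21}.) We find that a geodesic spends at most a fraction $e^{-cj/M_n}$ of its length in any cube of side $2^{-j}$.
\medskip

\noindent\textbf{Section~\ref{sec-variance}: A variance bound.}
By the last estimate, the scales $j>M_n^2$ contribute $O(1)$ to the variance of the logarithm of a distance. For the other scales we use Talagrand's hypercontractive method~\cite{Tal94}, in the semigroup form of~\cite{Cha14}, together with the averaging trick of Benjamini, Kalai and Schramm~\cite{BKS03}. Scale $j$ then contributes $O(1/j)$, so the variance is $O(1+\log M_n)$.
\medskip

\noindent\textbf{Sections~\ref{sec-gluing} and~\ref{sec-finish}: From cubes to points.}
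The variance bound provides short paths between small cubes. We extend them to prescribed endpoints through the cores. A resampling of the coarse field makes the extension cheap, and we arrive at
\[
M_n\le\exp\big(C\sqrt{1+\log M_n}\big)+\tfrac12M_n ,
\]
which implies Proposition~\ref{prop-M}.

\subsection{Connecting paths through cores}
\label{sec-cores}

We first record some standard Gaussian estimates.

\begin{lem}\label{lem-field}
Fix $R\ge1$.
\begin{enumerate}[(a)]
\item There are random variables $O_j(x)$ that bound the oscillation of $h_{m,j}$ on $B_{R2^{-j}}(x)$ for all $m\le j$, and that satisfy $\E e^{qO_j(x)}\le C_q$ for every $q>0$ and $\E e^{O_1(x)+\dots+O_j(x)}\le C^j$. For each $\ep>0$, with probability $1-O(2^{-j})$, these oscillations are at most $\ep j$ for all $x\in B_R$.
\item For $k\ge1$ and $s>0$, we have $\PP[\sup_{B_R}|h_k|>Ck+s]\le2e^{-s^2/(2k)}$.
\item If $X=\log D_n(K_1,K_2)$ for disjoint nonempty compact sets $K_1,K_2$, then $\PP[|X-\mathsf q_{1/2}[X]|>s]\le2e^{-s^2/(2\xi^2n)}$.
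\end{enumerate}
\end{lem}

\begin{proof}
The variables $Z_i:=2\sqrt d\,R2^{-i}\sup_{B_{R2^{-i}}(x)}|\nabla h_{i-1,i}|_2$ are i.i.d.\ with Gaussian tails. Taking $O_j(x):=\sum_{i=1}^j2^{i-j}Z_i$ gives the moment bounds in (a). The last assertion of (a) follows by a union bound over $2^{-j}\Z^d$, with $R+1$ in place of $R$. A union bound over this grid also gives $\E\sup_{B_R}|h_k|\le Ck$. Now (b) and (c) follow from Gaussian concentration, since $\sup|h_k|$ and $X/\xi$ are $1$-Lipschitz functions of the field in the supremum norm.
\end{proof}

Part (b) and the equalities $\ell_0=u_0=1$ give the crude bound
\begin{equation}\label{eq-crude}
2^{-Cn}\le\ell_n\le u_n\le2^{Cn}.
\end{equation}

\begin{defn}[The core of a cube]
Set $\kappa:=2^{-d-2}$. Let $m,j\le n$ and $T\in\CC_j$. If $j<n$, a \emph{core} of $T$ is a set of minimal $D_{m,n}(\cdot,\cdot;T)$-diameter among the closed subsets of $T$ with measure at least $(1-\kappa)\Leb(T)$. If $j=n$, the core is $T$ itself. In both cases $\omega_{m,n}(T)$ denotes the $D_{m,n}(\cdot,\cdot;T)$-diameter of the core.
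\end{defn}

Cores exist by compactness in the Hausdorff distance, and we fix one for each cube. Adding a function $f$ to the field multiplies $\omega_{m,n}(T)$ by a factor between $\min_Te^{\xi f}$ and $\max_Te^{\xi f}$. In particular $\omega_{m,n}(T)$ is measurable. Since $(1-\kappa)2^{-d}>\kappa$,
\begin{equation}\label{eq-meet}
\text{if $T\in\CC_j$ contains $T'\in\CC_{j+1}$, then their cores intersect.}
\end{equation}
For a point $x$ and a bounded set $A$, define
\begin{align*}
\Omega^j_{m,n}(x)&:=\sum_{i=j}^n\ \sum_{T\in\CC_i:\,x\in T}\omega_{m,n}(T),\qquad
\Sigma^j_{m,n}(A):=\sum_{T\in\CC_j\cup\CC_{j+1}:\,T\cap A\ne\emptyset}\omega_{m,n}(T),\\
\rho^j_{m,n}(A)&:=\sum_{i=j}^n2^{j-i}\max_{T\in\CC_i:\,T\cap A\ne\emptyset}\frac{\omega_{m,n}(T)}{\chi_{m,n}(T)}.
\end{align*}
The first quantity is the cost of reaching the cores of scale $j$ from $x$. The second is the cost of moving among these cores along $A$. The third compares cores with crossings at all finer scales.

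We omit the index $m$ when it is $0$. The next two lemmas are deterministic. In them we write $D=D_{m,n}$ and omit both $m$ and $n$.

\begin{lem}\label{lem-chain}
Let $j\le n$ and let $U$ be a $j$-box.
\begin{enumerate}[(a)]
\item If $x,y\in U$ and $|x-y|\le2^{-j-1}$, then $D(x,y;U)\le\Omega^j(x)+\Omega^j(y)$.
\item Let $j<n$ and let $A\subset U$ be compact and connected. Let each of $X_1,X_2$ be either a point of $A$ or a $j$-box in $U$ that meets $A$. With the convention that $\Omega^j$ vanishes on boxes,
\[
D(X_1,X_2;U)\le\Omega^j(X_1)+\Sigma^j(A)+\Omega^j(X_2).
\]
\end{enumerate}
\end{lem}

\begin{proof}
If $x\in T\in\CC_j$, choose cubes $T=T_j\supset\dots\supset T_n\ni x$ with $T_i\in\CC_i$. By~\eqref{eq-meet}, each point of the core of $T$ is within $D(\cdot,\cdot;T)$-distance $\Omega^j(x)$ of $x$. The two points in (a) lie in a common cube of $\CC_j$ inside $U$, so (a) follows.

For (b), consider the cubes of $\CC_j$ and the dyadic cubes of $\CC_{j+1}$ that lie in $U$ and meet $A$. The small cubes cover the connected set $A$. Any two small cubes that intersect lie in a common large cube, and each large cube contains a small one. By~\eqref{eq-meet}, the intersection graph of the cores of all these cubes is connected. The union of the cores therefore has $D(\cdot,\cdot;U)$-diameter at most $\Sigma^j(A)$. A point $x\in A$ is within distance $\Omega^j(x)$ of this union, and a $j$-box in $U$ that meets $A$ contains one of the cores.
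\end{proof}

Let $P$ be a path with $\diam P\ge4\cdot2^{-i}$. If $P$ meets $T\in\CC_i$, then it has length at least $\chi(T)$ in the interior of $3T$. No point belongs to more than $6^d$ of these interiors, so
\begin{equation}\label{eq-sum}
\sum_{T\in\CC_i:\,T\cap P\ne\emptyset}\chi(T)\le6^d\len(P;D).
\end{equation}
In the supercritical phase $\Omega^j(x)$ is very large for some points $x$. The next lemma shows that every path contains a point where it is not large compared with the length of the path.

\begin{lem}\label{lem-attach}
Let $j\le n$, and let $P\subset A$ be a path with $\diam P\ge4\cdot2^{-j}$. Then some $x\in P$ satisfies
\[
\Omega^j(x)\le6^d\rho^j(A)\len(P;D).
\]
\end{lem}

\begin{proof}
Some coordinate projection $\pi$ maps $P$ onto an interval $I$ of length at least $2^{-j}$. For $s\in I$, let $g(s)$ be the sum of $\omega(T)$ over the cubes $T\in\CC_j\cup\dots\cup\CC_n$ that meet $P$ and satisfy $s\in\pi(T)$. Then $\Omega^j(x)\le g(\pi(x))$ for $x\in P$. By~\eqref{eq-sum}, the average of $g$ over $I$ is at most
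\[
\sum_{i=j}^n2^{j-i}\sum_{T\in\CC_i:\,T\cap P\ne\emptyset}\omega(T)\le6^d\rho^j(A)\len(P;D).\qedhere
\]
\end{proof}

We turn to tail bounds for $\chi$ and $\omega$. We use the following consequence of the domination theorem of~\cite{LSS97} and the large deviation bound for the largest cluster in~\cite{DP96}. Given a range of dependence and $\eta>0$, there are $p_0,c>0$ with the following property. In a site percolation on $\Z^d$ with this range of dependence, suppose each site is closed with probability at most $p_0$. Then for large $N$, with probability at least $1-e^{-cN^{d-1}}$, a given cube of $N^d$ sites contains a connected set of at least $(1-\eta)N^d$ open sites.

\begin{lem}\label{lem-perc}
If $p$ is small enough, depending only on $d$ and $\rr$, then for $1\le k\le n$,
\[
\PP\big[\chi_{k,n}(\Sq)<c2^k\ell_{n-k}\big]+\PP\big[\omega_{k,n}(\Sq)>C2^{dk}u_{n-k}\big]\le Ce^{-c2^k}.
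\]
\end{lem}

\begin{proof}
We may assume that $N:=2^k$ is large. After rescaling, we work with the metric $D_{n-k}$ and the cube $[0,N]^d$.

Call a dyadic unit cube $T$ \emph{cheap} if $\chi_{n-k}(T)<\ell_{n-k}$. This event has probability at most $p$ and a bounded range of dependence. Any path from $[0,N]^d$ to $\partial[-N,2N]^d$ meets a chain of $N$ distinct dyadic unit cubes that starts in $[0,N]^d$ and in which consecutive cubes intersect. There are at most $N^d3^{dN}$ such chains. For each of them, the probability that at least half of its cubes are cheap is at most $2^Np^{cN}$. For small $p$, a union bound and~\eqref{eq-sum} give the first estimate.

Write $u=u_{n-k}$. For $v\in\Z^d$, let
\[
G_v:=\{y\in v+\Sq: D_{n-k}(v,y;B_{d+4}(v))\le(d+2)u\}.
\]
Call $v$ \emph{open} if $\Leb(G_v)\ge1-\kappa/3$ and $D_{n-k}(v,v';B_2(v))\le u$ for all nearest neighbors $v'$ of $v$. Since $d\ge2$, each $y\in v+\Sq$ can be reached from $v$ in at most $d+2$ steps of Euclidean length exactly $1$. Hence $\PP[y\notin G_v]\le(d+2)p$. By Markov's inequality, $v$ is closed with probability at most $2dp+3(d+2)p/\kappa$. For small $p$, with probability at least $1-e^{-cN}$, there is thus a connected set of at least $(1-\kappa/3)N^d$ open sites in $[d+4,N-d-4]^d$. The union of the corresponding sets $G_v$ is closed, has measure at least $(1-\kappa)N^d$, and has diameter at most $(N^d+2d+4)u$ for the internal metric on $[0,N]^d$.
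\end{proof}

We fix $p$ from now on.

\begin{lem}\label{lem-moment}
Fix $q,R\ge1$. For $n\geq0$, $t\ge e$ and $k:=\min\{n,\lceil\sqrt{\log t}\rceil\}$,
\begin{equation}\label{eq-tail}
\PP[\omega_n(\Sq)>tu_{n-k}]+\PP[\chi_n(\Sq)<t^{-1}\ell_{n-k}]\le Ct^{-q}.
\end{equation}
Moreover, let $m\le j\le n$, let $T,T'\in\CC_j$ be at distance at most $R2^{-j}$, and let $\diam A\le R2^{-j}$. Then
\begin{equation}\label{eq-moment}
\|\omega_{j,n}(T)\|_q\le C\ol u_{n-j},\qquad
\Big\|\frac{\omega_{m,n}(T)}{\chi_{m,n}(T')}\Big\|_q\le CM_{n-j},\qquad
\|\rho^j_{m,n}(A)\|_q\le CM_{n-j}.
\end{equation}
\end{lem}

\begin{proof}
By Lemma~\ref{lem-field}(b), we have $e^{\xi|h_k|}\le\sqrt t$ on $3\Sq$ except with probability $Ce^{-c(\log t)^{3/2}}$. For large $t$ we also have $\omega_{k,n}(\Sq)\le\sqrt t\,u_{n-k}$ and $\chi_{k,n}(\Sq)\ge\ell_{n-k}/\sqrt t$, except with probability $C\exp(-c2^{\sqrt{\log t}})$. Indeed, this follows from Lemma~\ref{lem-perc} if $k<n$, and it is deterministic if $k=n$ because $h_{n,n}=0$. This proves~\eqref{eq-tail} for every $q$.

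By scaling, \eqref{eq-tail} gives the first bound in~\eqref{eq-moment}. Since the same $k$ occurs in both terms of~\eqref{eq-tail}, it also gives the second bound for $m=j$. For $m<j$, the ratio changes by at most the exponential of $\xi$ times the oscillation of $h_{m,j}$ on $T\cup3T'$, so we can apply Lemma~\ref{lem-field}(a) and the Cauchy--Schwarz inequality. For the third bound we may assume $q\ge2d$. At most $C2^{d(i-j)}$ cubes of $\CC_i$ meet $A$, so the $i$th term of $\rho^j_{m,n}(A)$ has norm at most $C2^{(j-i)/2}M_{n-j}$.
\end{proof}

\subsection{The crossing exponent}
\label{sec-exponent}

In this subsection, \emph{with high probability} means with probability tending to $1$ as $j\to\infty$, uniformly in $n$. The errors $o(j)$ are deterministic and uniform in $n$. Define the \emph{coarse weight} of a path by
\[
w_j(P):=\sum_{T\in\CC_j:\,T\cap P\ne\emptyset}\ \min_{9T}e^{\xi h_j}.
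\]
A cube $T\in\CC_j$ has $D_j$-diameter at most $\sqrt d\max_Te^{\xi h_j}$. By Lemma~\ref{lem-field}(a), for fixed $R$ it holds with high probability that
\begin{equation}\label{eq-coarse}
w_j(P)\ge2^{-o(j)}D_j(x,y)\qquad\text{for all paths $P\subset B_R$ and all $x,y\in P$.}
\end{equation}

\begin{lem}\label{lem-theta}
The limit $\theta:=\lim_nn^{-1}\log_2\ell_n$ exists in $\R$. For each $\ep>0$ there is $j_0$ such that
\begin{equation}\label{eq-levels}
2^{(\theta-\ep)j}\ell_{n-j}\le\ell_n\le2^{(\theta+\ep)j}\,\ol u_{n-j}\qquad\text{for all }n\ge j\ge j_0.
\end{equation}
For fixed $R,\delta>0$, the following hold with high probability: $D_j(x,y)\ge2^{(\theta-\ep)j}$ whenever $x\in B_R$ and $|x-y|\ge\delta$; and $w_j(P)\ge2^{(\theta-\ep)j}$ for all paths $P\subset B_R$ with $\diam P\ge\delta$.
\end{lem}

\begin{proof}
Let $j\le n$ and $k:=j-\lceil\sqrt j\rceil$. By scaling, Lemmas~\ref{lem-field}(b) and~\ref{lem-perc}, and union bounds over $\CC_k$, with high probability $\sup_{B_3}|h_{k,j}|=o(j)$ and $\chi_{j,n}(T)\ge\ell_{n-j}$ for all $T\in\CC_k$ that meet $3\Sq$. Let $P\subset3\Sq$ be a path that realizes $\chi_n(\Sq)$. By~\eqref{eq-sum}, \eqref{eq-coarse} and Lemma~\ref{lem-field}(c), with high probability
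\[
\chi_n(\Sq)\ge2^{-o(j)}\ell_{n-j}\,w_k(P)\ge2^{-o(j)}\ell_{n-j}\,\chi_k(\Sq)\ge2^{-o(j)}\ell_{n-j}\,\ell_k .
\]
Hence $\ell_n\ge2^{-o(j)}\ell_k\ell_{n-j}$. Iterating with $j$ fixed gives $\liminf_nn^{-1}\log_2\ell_n\ge j^{-1}\log_2\ell_k-o(1)$. As $j$ varies, $k$ takes every large value. So the limit $\theta$ exists, and it is finite by~\eqref{eq-crude}. The first inequality in~\eqref{eq-levels} follows as well.

The second inequality is clear for $j=n$, so let $j<n$. Now take $P\subset3\Sq$ to realize $\chi_j(\Sq)$. Apply Lemma~\ref{lem-chain}(b) to $\Sq$ and to a dyadic cube of $\CC_j$ that contains the endpoint of $P$ and lies outside the interior of $3\Sq$. This gives $\chi_n(\Sq)\le\Sigma^j_n(P)$. With high probability $\sup_{B_3}|h_{j,j+1}|=o(j)$. Together with~\eqref{eq-moment}, Lemma~\ref{lem-field}(a) and a union bound, this shows that with high probability
\[
\omega_n(T)\le2^{o(j)}\,\ol u_{n-j}\min_{3T}e^{\xi h_j}\le2^{o(j)}\,\ol u_{n-j}\,\chi_j(T)
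\]
for all $T\in\CC_j\cup\CC_{j+1}$ that meet $3\Sq$. By~\eqref{eq-sum} and Lemma~\ref{lem-field}(c), with high probability $\chi_n(\Sq)\le2^{o(j)}\ol u_{n-j}\chi_j(\Sq)\le2^{\theta j+o(j)}\ol u_{n-j}$, as required.

For the last assertion, fix $i$ with $2^{1-i}\le\delta$. For $x,y$ as in the statement,
\[
D_j(x,y)\ge\exp\Big(-\xi\sup_{B_{R+2}}|h_i|\Big)\min_{T\in\CC_i:\,T\cap B_R\neq\emptyset}\chi_{i,j}(T).
\]
The minimum is over finitely many variables with the law of $\chi_{j-i}(\Sq)$, so it is $2^{\theta j+o(j)}$ with high probability. The bound on $w_j(P)$ now follows from~\eqref{eq-coarse}.
\end{proof}

The next lemma turns a short path with unknown endpoints into one with roughly prescribed endpoints. It is our only use of rotational symmetry.

\begin{lem}\label{lem-rotate}
For $R,r,\delta>0$ there is $N<\infty$ with the following property. Suppose that, with probability at least $a$, some path of $D_n$-length at most $t$ starts in $B_R$ and ends at Euclidean distance at least $r$ from its starting point. Then for all $x,y$ with $|x-y|_2=r$,
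\[
\PP\big[D_n(B_\delta(x),B_\delta(y);B_{r+\delta}(x))\le t\big]\ge a/N.
\]
\end{lem}

\begin{proof}
Stop the path when it first reaches Euclidean distance $r$ from its starting point. By compactness there are $N$ deterministic pairs $(x_i,y_i)$ with $|x_i-y_i|_2=r$ such that, for some $i$, the endpoints of the stopped path are within Euclidean distance $\delta$ of $x_i$ and $y_i$. The stopped path then stays within Euclidean distance $r+\delta$ of $x_i$. For some fixed $i$, such a path exists with probability at least $a/N$. Apply an isometry that takes $(x_i,y_i)$ to $(x,y)$.
\end{proof}

\subsection{Geodesics spend little time in small cubes}
\label{sec-geodesics}

In this subsection and the next, $U=B_R$ with $R\ge1$ and $2R\in\Z$. Set $R_0:=2\rr+4$ and $r_i:=R_02^{-i}$, and define the \emph{shell}
\[
A_i(z):=\{x:r_i\le|x-z|\le2r_i\}.
\]
A \emph{crossing} of a shell is a path in it that joins its two boundary components. For $m\le i<n$, let
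\[
Y_{m,n}^i(z):=\rho^i_{m,n}(A_i(z))+\sum_{l=i}^{i+1}\max\Big\{\frac{\omega_{m,n}(T)}{\chi_{m,n}(T')}:T,T'\in\CC_l\text{ meet }A_i(z)\Big\}.
\]
We call $A_i(z)$ \emph{good} if $Y^i_{0,n}(z)\le C_*M_n$, where $C_*$ is chosen in the next lemma. For $j\le n$, let $I_j:=3\Z\cap[j/2,3j/4]$. Let $\mathcal E_{j,n}(U)$ be the event that, for each $z\in U\cap2^{-j}\Z^d$, at least $j/30$ of the shells $A_i(z)$ with $i\in I_j$ are good.

\begin{lem}\label{lem-good}
There is $C_*$, depending only on $d,\xi,\KK$, such that $\PP[\mathcal E_{j,n}(U)]\ge1-C2^{-j}$ for all $60\le j\le n$. Here $C$ may depend on $U$.
\end{lem}

\begin{proof}
Fix $z$. The variable $Y^i_{i,n}(z)$ depends only on the noise over $\{y:r_i/2\le|y-z|\le5r_i/2\}$. These regions are disjoint for $i\in I_j$, so the variables are independent. By~\eqref{eq-moment}, each exceeds $aM_n$ with probability at most $C/a$. For $a>C$, the probability that at least $j/60$ of them do so is at most $2^j(C/a)^{j/60}$.

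Take $O_i(z)$ from Lemma~\ref{lem-field}(a), with radius $3R_0$. The probability that $O_i(z)>a$ for at least $j/60$ values of $i\le j$ is at most $C^je^{-aj/60}$. Choose $a$ so that both of these bounds are at most $2^{-(d+1)j}$, and put $C_*:=ae^{\xi a}$. Since $Y^i_{0,n}(z)\le e^{\xi O_i(z)}Y^i_{i,n}(z)$ and $\#I_j\ge j/15$, a union bound over $z$ finishes the proof.
\end{proof}

The following lemma takes the place of a short loop around an annulus. Lengths in the rest of this subsection are $D_n$-lengths.

\begin{lem}\label{lem-join}
There is a constant $C$, independent of $U$, such that the following hold.
\begin{enumerate}[(a)]
\item Let $A=A_i(z)$ be a good shell with $z\in U$ and $2r_i\le1$, and let $P\subset U$ be a crossing of $A$. Let $X$ be either a crossing of $A$ in $U$, or an $i$-box in $U$ that meets $A$; in the second case set $\len X:=0$. Then
\[
D_n(P,X;U)\le CM_n(\len P+\len X).
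\]
\item Let $j\le n$ be large, and suppose that $\mathcal E_{j,n}(U)$ occurs. Let $P,P'\subset U$ be paths of diameter greater than $4R_02^{-j/2}$ that both meet $B_{2^{-j}}(x)$, for some $x\in U$. Then
\[
D_n(P,P';U)\le CM_nj^{-1}(\len P+\len P').
\]
\end{enumerate}
\end{lem}

\begin{proof}
We first check that $A\cap U$ is connected. After reflecting coordinates, we may assume that $z+[0,2r_i]^d\subset U$. A point $x\in A\cap U$ has a coordinate $a$ with $|x_a-z_a|\ge r_i$. Move another coordinate $x_b$ to $z_b+2r_i$, and then do the same with all the remaining coordinates. This joins $x$ to $z+(2r_i,\dots,2r_i)$ inside $A\cap U$.

Lemma~\ref{lem-attach} gives $x\in P$ with $\Omega^i_n(x)\le CM_n\len P$, and it gives a similar point on $X$ if $X$ is a crossing. For $l=i,i+1$, the path $P$ meets a cube $T'\in\CC_l$, and $\chi_n(T')\le\len P$. A bounded number of cubes of $\CC_i\cup\CC_{i+1}$ meet $A$, and $A$ is good, so $\Sigma^i_n(A)\le CM_n\len P$. Part (a) now follows from Lemma~\ref{lem-chain}(b), applied to $A\cap U$.

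For (b), take $z\in U\cap2^{-j}\Z^d$ with $|z-x|\le2^{-j}$. Both paths contain crossings of $A_i(z)$ for every $i\in I_j$. These shells are disjoint, so in some good shell the two crossings have total length at most $30j^{-1}(\len P+\len P')$. Apply (a) in that shell.
\end{proof}

We can now give our version of the argument in~\cite[Section 2.4]{Pfe21}.

\begin{lem}\label{lem-spread}
Let $K_1,K_2\subset U$ be disjoint boxes. Let $j\le n$ be large in terms of $K_1$ and $K_2$, and suppose that $\mathcal E_{j,n}(U)$ occurs. Let $P$ be any path that realizes $D_n(K_1,K_2;U)$, and let $\mu$ be its $D_n$-length measure, normalized to have mass $1$. Then
\[
\sup_{y\in\R^d}\mu(B_{\rr2^{-j}}(y))\le e^{-cj/M_n}.
\]
\end{lem}

\begin{proof}
Parametrize $P:[0,L]\to U$ by length. If $B_{\rr2^{-j}}(y)$ meets $P$, then it is contained in $B_{r_j}(z)$ for some $z\in U\cap2^{-j}\Z^d$. For $r\ge r_j$, let $\sigma(r)$ and $\tau(r)$ be the first and last times at which $P$ is in $B_r(z)$. Put $\phi(r):=\tau(r)-\sigma(r)$. This function is nondecreasing and at most $L$.

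Suppose that $i\in I_j$ and that $A_i(z)$ is good. If $P(0)\notin B_{2r_i}(z)$, then $P$ crosses $A_i(z)$ during $[\sigma(2r_i),\sigma(r_i)]$. If instead $P(0)\in B_{2r_i}(z)$, then $K_1$ meets $A_i(z)$, because $K_1$ is connected and $j$ is large. The same alternative holds at the other end of $P$. At least one end gives a crossing, since the distance between $K_1$ and $K_2$ exceeds $4r_i$.

Lemma~\ref{lem-join}(a) therefore lets us bypass the segment $P([\sigma(r_i),\tau(r_i)])$. It gives a path in $U$ from $K_1$ to $K_2$ of length at most
\[
L-\phi(r_i)+CM_n\big(\phi(2r_i)-\phi(r_i)\big).
\]
This is at least $L$, so $\phi(r_i)\le(1-c/M_n)\phi(2r_i)$. Multiplying over the good shells gives $\phi(r_j)\le(1-c/M_n)^{j/30}L$.
\end{proof}

\subsection{A variance bound}
\label{sec-variance}

We use the following standard facts; see~\cite{Bog98,Cha14}. Put $H:=L^2(\R^d\times(0,\infty))$. Let $F$ be a square integrable function of $W$ that is Lipschitz under shifts of $W$ by elements of $H$. Then $F$ has an $H$-valued gradient $\nabla F$, and for each $\varphi\in H$ its derivative in the direction $\varphi$ a.s.\ exists and equals $\langle\nabla F,\varphi\rangle$. If $(\mathsf P_s)$ is the Ornstein--Uhlenbeck semigroup, then
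\begin{equation}\label{eq-ou}
\Var F=\int_0^\infty e^{-s}\,\E\langle\nabla F,\mathsf P_s\nabla F\rangle\,ds\le\E\|\nabla F\|_H^2 .
\end{equation}
For a real random variable $G\in L^2$, Nelson's hypercontractive inequality gives
\begin{equation}\label{eq-hyper}
\E[G\,\mathsf P_sG]=\|\mathsf P_{s/2}G\|_2^2\le\|G\|^2_{1+e^{-s}}.
\end{equation}
Let $\mathcal F_j$ be the $\sigma$-algebra generated by $W$ on $\R^d\times(2^{-j},1)$.

\begin{prop}\label{prop-variance}
Fix disjoint boxes $K_1,K_2\subset U$ and $\delta>0$. Let $F_n:=\log D_n(K_1,K_2;U)$, and let $\ol F_n$ be the average of $\log D_n(K_1+z,K_2+z;U+z)$ over $z\in B_\delta$. Then for $0\le j\le n$,
\[
\E\Var(F_n\mid\mathcal F_j)\le C\sum_{i\ge j}e^{-ci/M_n}\qquad\text{and}\qquad\Var\ol F_n\le C(1+\log M_n).
\]
\end{prop}

\begin{proof}
The variable $F_n$ is a Lipschitz function of $h_n$ in the supremum norm, so the facts above apply. Let $\mu$ be as in Lemma~\ref{lem-spread}. For continuous $f$ and $a\in\R$,
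\[
F_n(h_n+af)\le F_n(h_n)+\log\int e^{\xi af}d\mu ,
\]
with equality at $a=0$. So the derivative at $a=0$, when it exists, is $\xi\int f\,d\mu$. Using a countable dense set of directions in $H$, we find that a.s., for every choice of the geodesic,
\[
\nabla F_n(y,t)=\xi\|\KK\|_\infty t^{-\frac{d+1}2}G(y,t)\mathbf 1_{2^{-n}<t<1},\qquad
G(y,t):=\frac1{\|\KK\|_\infty}\int\KK\Big(\frac{y-x}t\Big)\mu(dx).
\]
Let $i<n$ and $t\in(2^{-i-1},2^{-i})$. Then $G(y,t)\le\mu(B_{\rr2^{-i}}(y))$. Lemmas~\ref{lem-good} and~\ref{lem-spread} show that $\E\sup_yG(y,t)\le Ce^{-ci/M_n}$; small values of $i$ are absorbed in $C$. Therefore
\begin{equation}\label{eq-G}
0\le G\le1,\qquad\int G(y,t)\,dy\le Ct^d,\qquad\int\E[G(y,t)^2]\,dy\le Ct^de^{-ci/M_n}.
\end{equation}
The first assertion follows from the inequality in~\eqref{eq-ou}, applied to the noise with $t<2^{-j}$.

The gradient of $\ol F_n$ has the same form, with $G$ replaced by the average $\ol G$ of the corresponding functions for the translated sets. By Jensen's inequality, $\ol G$ satisfies~\eqref{eq-G}. By stationarity it also satisfies
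\[
\E\ol G(y,t)=(2\delta)^{-d}\int_{B_\delta}\E G(y-z,t)\,dz\le Ct^d .
\]
Since $0\le\ol G\le1$ and $2/(1+e^{-s})=1+\tanh(s/2)$, the inequality~\eqref{eq-hyper} gives
\[
\int\E[\ol G\,\mathsf P_s\ol G]\,dy\le\int(\E\ol G)^{1+\tanh(s/2)}dy\le Ct^d\,2^{-di\tanh(s/2)} .
\]
The left side is also at most $\int\E[\ol G^2]\,dy\le Ct^de^{-ci/M_n}$. We insert these two bounds in~\eqref{eq-ou} and use $\int_0^\infty e^{-s}2^{-di\tanh(s/2)}ds\le C/(1+i)$. This yields
\[
\Var\ol F_n\le C\sum_{i\le M_n^2}\frac1{1+i}+C\sum_{i>M_n^2}e^{-ci/M_n}\le C(1+\log M_n).\qedhere
\]
\end{proof}

For an integer $k\ge d$, put $\delta_k:=2^{-k-2}$ and define the cube-to-cube quantile
\[
b_n(k):=\sup_{|y|_2=1}\mathsf q_{1-p/4}\big[D_n(B_{\delta_k},B_{\delta_k}(y);B_{7/4})\big].
\]

\begin{lem}\label{lem-b}
For each $k\ge d$ there is $C_k$ such that $b_n(k)\le\ell_n\exp\big(C_k\sqrt{1+\log M_n}\big)$ for all $n$.
\end{lem}

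\begin{proof}
Write $\delta=\delta_k$ and fix $y$ with $|y|_2=1$. Let $K_1$ and $K_2$ be the unions of the dyadic cubes of side $\delta/4$ that meet $B_{\delta/4}$ and $B_{\delta/4}(y)$, respectively. These are disjoint boxes, and only finitely many pairs arise as $y$ varies. Define $\ol F_n$ with $U=B_{3/2}$, averaging over $z\in B_{\delta/8}$. Then
\[
D_n(B_\delta,B_\delta(y);B_{7/4})\le e^{\ol F_n}\le D_n(B_{\delta/8},B_{\delta/8}(y);B_{1+\delta/8}).
\]
Since $\PP[\chi_n(\Sq)\le\ell_n]\ge p$, Lemma~\ref{lem-rotate} shows that $\PP[\ol F_n\le\log\ell_n]\ge c_k>0$. Two applications of Chebyshev's inequality give $\mathsf q_{1-p/4}[\ol F_n]\le\log\ell_n+C_k(\Var\ol F_n)^{1/2}$. Now apply Proposition~\ref{prop-variance}.
\end{proof}

\subsection{From distances between cubes to distances between points}
\label{sec-gluing}

To extend a cube-to-cube path to given endpoints, we attach it to the cores at a small scale $2^{-J}$ and then travel through cores of larger cubes. This is cheap if the coarse field is typical at the point of attachment. We arrange this by choosing the path with an independent copy of $h_J$, at the price of a factor $2^{CJ}$ in its length.

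\begin{prop}\label{prop-glue}
There is $C_0$, depending only on $d,\xi,\KK$, with the following property. For every $\ep>0$ and every $k$ that is large enough in terms of $\ep$, there is $J_0$ such that for all $n\ge J\ge J_0$,
\begin{equation}\label{eq-glue}
u_n\le2^{C_0J}b_n(k)+2^{(\ep-\theta)J}M_{n-J}\,b_n(k)+\sum_{i=k}^n2^{\ep i}\,\ol u_{n-i}.
\end{equation}
\end{prop}

\begin{proof}
Fix $y$ with $|y|_2=1$, and write $\delta=\delta_k$ and $b=b_n(k)$. Let $\eta>0$ be small in terms of $\ep$. We require $8\cdot2^{-J_0}\le\delta$.
\medskip

\noindent\textit{Step 1: Choosing the path and two points on it.}
Let $h'_J$ be a copy of $h_J$ that is independent of $W$. Let $D'$ be defined as $D_n$ is, but from the field $h'_J+h_{J,n}$. It has the law of $D_n$. Let $w'_J$ be the coarse weight for $h'_J$. If $J_0$ is large, then with probability at least $1-p/2$ all of the following hold.
\begin{enumerate}[(i)]
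\item There is a path $P\subset B_{7/4}$ from $B_\delta$ to $B_\delta(y)$ with $\len(P;D')\le b$.
\item $\xi|h'_J|\le C_1J$ on $B_2$, where $C_1$ depends only on $d,\xi,\KK$.
\item $w'_J(P')\ge2^{(\theta-\eta)J}$ for all paths $P'\subset B_2$ with $\diam P'\ge\delta$.
\item $\rho^J_{J,n}(9T)\le2^{\eta J}M_{n-J}$ for all $T\in\CC_J$ that meet $B_2$.
\end{enumerate}
These come from the definition of $b$, Lemma~\ref{lem-field}(b), Lemma~\ref{lem-theta}, and~\eqref{eq-moment} with a union bound, respectively.

Suppose that (i)--(iv) hold. Let $P'$ be the path $P$ stopped when it hits $\partial B_{2\delta}$, so that $\diam P'\ge\delta\ge8\cdot2^{-J}$. For each $T\in\CC_J$ that meets $P'$, choose a subpath $P_T\subset9T$ of $P'$ with diameter at least $4\cdot2^{-J}$. No point lies in more than $19^d$ of the cubes $9T$, so
\[
w'_J(P')\,\min_T\len(P_T;D_{J,n})\le\sum_T\len(P_T;D')\le19^db .
\]
Apply Lemma~\ref{lem-attach} for the metric $D_{J,n}$ to the minimizing subpath, and argue in the same way at the other end of $P$. We obtain points $x_1\in P\cap B_{2\delta}$ and $x_2\in P\cap B_{2\delta}(y)$ such that
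\begin{equation}\label{eq-step1}
\Omega^J_{J,n}(x_1)+\Omega^J_{J,n}(x_2)\le C2^{(2\eta-\theta)J}M_{n-J}\,b,\qquad D_{J,n}(x_1,x_2;B_{7/4})\le e^{C_1J}b .
\end{equation}
These points are chosen using only $h'_J$ and $h_{J,n}$.
\medskip

\noindent\textit{Step 2: Restoring the coarse field.}
Consider three more conditions.
\begin{enumerate}[(i)]
\setcounter{enumi}{4}
\item $h_i(x)\le\eta i$ for $x\in\{x_1,x_2\}$ and $k\le i\le J$, and also for $x\in\{0,y\}$ and $k\le i\le n$.
\item For $k\le i\le n$ and all $T\in\CC_i$ that meet $B_2$, we have $\omega_{i,n}(T)\le2^{\eta i}\ol u_{n-i}$, and $h_i$ has oscillation at most $\eta i$ on $3T$.
\item $\xi|h_J|\le C_1J$ on $B_2$.
\end{enumerate}
The fields $(h_i)_{i\le J}$ are independent of $(h'_J,h_{J,n})$. Conditioning on the latter pair to treat $x_1$ and $x_2$, we see that the probability that (i)--(iv) hold and (v) fails is at most $4\sum_{i\ge k}e^{-\eta^2i/2}$. By~\eqref{eq-moment} and Lemma~\ref{lem-field}(a), condition (vi) fails with probability $O(2^{-k})$. So if $k$ is large in terms of $\eta$, and then $J_0$ is large, (i)--(vii) all hold with probability at least $1-p$.

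Work on this event. For $x$ and $i$ as in (v), each cube $T\in\CC_i$ that contains $x$ satisfies $\omega_n(T)\le e^{2\xi\eta i}2^{\eta i}\ol u_{n-i}$, and there are at most $3^d$ such cubes. For $a=1,2$ we have $h_J\le2\eta J$ on $B_{2^{-J}}(x_a)$, so $\Omega^J_n(x_a)\le e^{2\xi\eta J}\Omega^J_{J,n}(x_a)$. Since $2\delta=2^{-k-1}$, Lemma~\ref{lem-chain}(a), condition (vii) and~\eqref{eq-step1} give
\begin{align*}
D_n(0,y;B_{7/4})&\le\Omega^k_n(0)+\Omega^k_n(x_1)+e^{2C_1J}b+\Omega^k_n(x_2)+\Omega^k_n(y)\\
&\le e^{2C_1J}b+Ce^{2\xi\eta J}2^{(2\eta-\theta)J}M_{n-J}\,b+4\cdot3^d\sum_{i=k}^ne^{2\xi\eta i}2^{\eta i}\,\ol u_{n-i}.
\end{align*}
For $\eta$ small and $k,J_0$ large, this is at most the right side of~\eqref{eq-glue}. The estimates are uniform in $y$, so~\eqref{eq-glue} follows from the definition of $u_n$.
\end{proof}

\subsection{Completing the proofs of Theorem~\ref{thm-exponent} and Proposition~\ref{prop-M}}
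\label{sec-finish}

We apply Proposition~\ref{prop-glue} twice, first with $J$ proportional to $n$ and then with $J$ of order $\sqrt{1+\log M_n}$.

\begin{proof}[Proof of Theorem~\ref{thm-exponent}]
Set $\wt Q:=\theta/\xi$. The lower bound on $D_n(K_1,K_2)$ is contained in Lemma~\ref{lem-theta}. For the upper bound, choose interior points $x\in K_1$ and $y\in K_2$, and fix $k\ge0$ with $2^k\ge|x-y|_2$. The variable $\chi_n([0,2^k]^d)$ has the law of $\chi_{k,n+k}(\Sq)$, which is at most $e^{\xi\sup_{3\Sq}|h_k|}\chi_{n+k}(\Sq)$. It is therefore at most $2^{\theta n+o(n)}$ with probability tending to $1$. By Lemma~\ref{lem-rotate}, $D_n(K_1,K_2)\le2^{\theta n+o(n)}$ with probability bounded below. By Lemma~\ref{lem-field}(c), a bound of this form holds with probability tending to $1$.

We have $\xi Q\ge\theta$ because $\lambda_n\ge\ell_n$. We have $Q\ge0$ because $D_n(0,e_1)\ge\min_{B_{2^{-n}}}e^{\xi h_n}$, which is $2^{o(n)}$ in probability. Since $\lambda_n\le u_n$, it remains to show that
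\[
\beta:=\limsup_nn^{-1}\log_2u_n\le\max\{\theta,0\}.
\]
Suppose not. Take $\ep=\beta/4$, and take $k$ large enough for Proposition~\ref{prop-glue} and such that $\sum_{i\ge k}2^{-\beta i/4}\le1/2$. Let $J=\lfloor\eta n\rfloor$, where $\eta\in(0,1)$ satisfies $\theta+C_0\eta<\beta$. By~\eqref{eq-crude} and Lemma~\ref{lem-b}, $b_n(k)\le2^{\theta n+o(n)}$. Also $M_m\le2^{(\beta-\theta)m+o(m)}$. The first two terms on the right of~\eqref{eq-glue} are thus at most
\[
2^{(\theta+C_0\eta)n+o(n)}\qquad\text{and}\qquad2^{(\beta-3\beta\eta/4)n+o(n)}.
\]
Hence there is $\beta'\in(\beta/2,\beta)$ such that $u_n\le2^{\beta'n}+\sum_{i=k}^n2^{\beta i/4}\ol u_{n-i}$ for all large $n$. If $a\ge2$ and $u_m\le a2^{\beta'm}$ for all $m<n$, then this gives $u_n\le(1+a/2)2^{\beta'n}\le a2^{\beta'n}$. By induction $u_n=O(2^{\beta'n})$, which contradicts the definition of $\beta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-M}]
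By Theorem~\ref{thm-exponent}, $\theta=\xi Q>0$. Take $\ep=\theta/4$. The first inequality in~\eqref{eq-levels} gives $\ol u_{n-i}\le2^{-3\theta i/4}M_n\ell_n$ for $j_0\le i\le n$. We can therefore fix $k$, independently of $n$, such that Proposition~\ref{prop-glue} applies and the sum in~\eqref{eq-glue} is at most $M_n\ell_n/4$.

Put $\Lambda_n:=\exp(C_k\sqrt{1+\log M_n})$, so that $b_n(k)\le\Lambda_n\ell_n$ by Lemma~\ref{lem-b}. Let $J$ be the smallest integer with $J\ge J_0$ and $2^{-3\theta J/4}\Lambda_n\le1/4$. Then $J\le C\sqrt{1+\log M_n}$. If $J\le n$, then~\eqref{eq-glue} gives $u_n/\ell_n\le2^{C_0J}\Lambda_n+M_n/2$. If $J>n$, then~\eqref{eq-crude} gives $u_n/\ell_n\le2^{CJ}$. In either case,
\[
\frac{u_n}{\ell_n}\le\exp\big(C\sqrt{1+\log M_n}\big)+\frac{M_n}2 .
\]
The right side is nondecreasing in $n$, so it also bounds $M_n$. Since $M_n$ is finite, we conclude that $\log(M_n/2)\le C\sqrt{1+\log M_n}$. This bounds $M_n$ by a constant.
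\end{proof}

\section{Subsequential limits and their properties}
\label{sec-limits}

Except in the proof of Proposition~\ref{prop-sharp}, we assume from now on that $Q>0$. Thus $\theta=\xi Q$, and $M_n$ is bounded.

\subsection{Distance estimates and tightness}

\begin{lem}\label{lem-lambda}
We have $\ol u_n\le C\ell_n$. For each $\ep>0$ there is $C_\ep$ such that
\[
C_\ep^{-1}2^{(\theta-\ep)j}\le\lambda_n/\lambda_{n-j}\le C_\ep2^{(\theta+\ep)j}\qquad\text{for all }0\le j\le n.
\]
\end{lem}

\begin{proof}
Take $j_0$ from~\eqref{eq-levels} with $\ep=\theta/2$. For $j_0\le m\le n$, the two inequalities there and Proposition~\ref{prop-M} give
\[
u_m\le C\ell_m\le C\ol u_{m-j_0}\le C\max_{i\le n-j_0}\ell_i\le C\ell_n .
\]
The values $m<j_0$ cause no difficulty, since $\inf_n\ell_n>0$. So $\ell_n$, $\lambda_n$ and $\ol u_n$ are comparable. The second assertion now follows from~\eqref{eq-levels} for large $j$, and then for all $j$ because $\ol u_n$ is nondecreasing.
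\end{proof}

For $R\ge1$, $\ep>0$ and $k\le n$, let $\mathcal G_{k,n}(R,\ep)$ be the following event. For every $j$ with $k\le j\le n$, we have $\rho^j_n(B_R)\le2^j$, and
\begin{equation}\label{eq-cube}
\lambda_n^{-1}\chi_n(T)\ge2^{-(\theta+\ep)j}e^{\xi h_j(x)},\qquad\lambda_n^{-1}\omega_n(T)\le2^{-(\theta-\ep)j}e^{\xi h_j(x)}
\end{equation}
for all $T\in\CC_j$ that meet $B_R$ and all $x\in T$.

\begin{lem}\label{lem-G}
For fixed $R$ and $\ep$, we have $\PP[\mathcal G_{k,n}(R,\ep)]\ge1-C2^{-k}$ for all $k\le n$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem-lambda}, the quantile $\ell_{n-k}$ in~\eqref{eq-tail} is at least $c\lambda_n/t$. Together with~\eqref{eq-moment}, this shows that for $T\in\CC_j$ the variables $\lambda_{n-j}/\chi_{j,n}(T)$ and $\omega_{j,n}(T)/\lambda_{n-j}$ are bounded in every $L^q$. A union bound and Lemmas~\ref{lem-field}(a) and~\ref{lem-lambda} now show that~\eqref{eq-cube} fails at scale $j$ with probability $O(2^{-j})$. By~\eqref{eq-moment}, we also have $\|\rho^j_n(B_R)\|_{2d}\le C\sum_{i\ge j}2^{j-i}2^{i/2}\le C2^{j/2}$, so $\PP[\rho^j_n(B_R)>2^j]\le C2^{-j}$. Sum over $j\ge k$.
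\end{proof}

Take $\ep=\theta/2$ in~\eqref{eq-cube} and apply a Gaussian tail bound to $h_j(x)$. We find that
\begin{equation}\label{eq-Omega}
\lambda_n^{-1}\Omega^k_n(x)\to0\quad\text{in probability as $k\to\infty$, uniformly over $n\ge k$ and deterministic $x\in B_R$.}
\end{equation}
After rescaling and translating, Lemma~\ref{lem-perc} also shows that
\begin{equation}\label{eq-far}
\PP[\DD_n(B_R,\partial B_{3R})<cR]\le Ce^{-cR}\qquad\text{for all $n$ and all $R\in\{1,2,4,\dots\}$.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm-main}(a)]
Let $x,y$ lie in a box $V$. For fixed $k$, the variables $\lambda_n^{-1}\Sigma^k_n(V)$ are tight by~\eqref{eq-moment} and Lemma~\ref{lem-lambda}. By Lemma~\ref{lem-chain}(b) and~\eqref{eq-Omega}, the variables $\DD_n(x,y;V)$ are tight. A point of $K_1$ can be joined to a point of $K_2$ by a finite sequence of points in which consecutive ones lie in a common box inside $U$. So $\DD_n(K_1,K_2;U)$ is tight.

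For all large $k$, $D_n(K_1,K_2)$ is at least the minimum of $\chi_n(T)$ over the cubes $T\in\CC_k$ that meet $K_1$. By Lemma~\ref{lem-G}, the reciprocals of $\DD_n(K_1,K_2;U)$ are tight as well.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-sharp}]
Suppose that the conclusion of Theorem~\ref{thm-main}(a) holds for $U=\R^d$ with constants $a_n>0$. For $1\le k\le n$ and $T=[0,2^{-k}]^d$,
\[
D_n(0,e_1)\ge e^{\xi h_k(0)-\xi O_k(0)}\chi_{k,n}(T),
\]
where $O_k$ is as in Lemma~\ref{lem-field}(a) with $R=2$. The variables $D_n(0,e_1)/a_n$, $a_{n-k}/\chi_{k,n}(T)$ and $O_k(0)$ are tight as $n$ and $k$ vary. Also $\PP[h_k(0)\ge\sqrt{k\log2}]>1/10$. Hence $a_n\ge ce^{\xi\sqrt{k\log2}}a_{n-k}$, with $c$ independent of $n$ and $k$. Fixing a large $k$, we see that $a_n$ grows exponentially. Since $\lambda_n\ge ca_n$, this gives $Q>0$.
\end{proof}

\subsection{Constructing the limit}

We can avoid passing through convergence in law, because the fine scales of the noise have uniformly little influence. The same phenomenon underlies the proof of measurability in~\cite[Section 2.5]{Pfe21}.

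\begin{lem}\label{lem-compact}
For any boxes $K_1,K_2$, the sequence $(\DD_n(K_1,K_2))_n$ is relatively compact for convergence in probability.
\end{lem}

\begin{proof}
We may assume that the boxes are disjoint. Let $U$ be a cube $B_R$, with $R$ an integer, that contains both. Put $X_n:=\log\DD_n(K_1,K_2;U)$. By Propositions~\ref{prop-M} and~\ref{prop-variance}, $\Var X_n\le C$ and
\[
\|X_n-\E[X_n\mid\mathcal F_j]\|_2\le Ce^{-cj}.
\]
The proof of Theorem~\ref{thm-main}(a) shows that the $X_n$ are tight, so their means are bounded.

Fix $j$. For $n\ge j$, we have $\E[X_n\mid\mathcal F_j]=\Phi_n(h_j|_U)$, where $\Phi_n$ is a $\xi$-Lipschitz function on the separable space $C(U)$. The values $\Phi_n(0)$ are bounded because the means are. Every subsequence of $(\Phi_n)$ therefore has a further subsequence that converges pointwise. Along it, $\Phi_n(h_j|_U)$ converges in $L^2$ by dominated convergence. Letting $j\to\infty$, we see that $(X_n)$ is totally bounded in $L^2$.

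Finally, by~\eqref{eq-far} and tightness, the probability that $\DD_n(K_1,K_2)\ne\DD_n(K_1,K_2;B_{3R})$ tends to $0$ as $R\to\infty$ along powers of two, uniformly in $n$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}(b)]
\textit{Step 1: The subsequence.}
By Lemma~\ref{lem-compact} and a diagonal argument, we may assume that $\DD_n(K_1,K_2)$ converges in probability to a limit $\Delta(K_1,K_2)$ for all boxes $K_1,K_2$. By part (a), the limit is a.s.\ positive if the boxes are disjoint. Choose a further subsequence $n_m\ge m$, and write $\DD^m:=\DD_{n_m}$. If it is sparse enough, then the Borel--Cantelli lemma shows that the following hold almost surely.
\begin{enumerate}[(i)]
\item For all large $m$, $|\DD^m(K_1,K_2)-\Delta(K_1,K_2)|\le1/m$ for all $m$-boxes $K_1,K_2\subset B_m$.
\item For each integer $R\ge1$, the event $\mathcal E_{m,n_m}(B_R)$ occurs for all large $m$.
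\item $\lim_m\DD^m(B_R,\partial B_{3R})\ge cR$ for all large powers of two $R$.
\end{enumerate}
Here (ii) uses Lemma~\ref{lem-good} and (iii) uses~\eqref{eq-far}. The limit in (iii) exists because the distance is a minimum of finitely many distances between boxes.

We note two consequences. By (iii), paths of bounded $\DD^m$-length that start in a bounded set remain in a bounded set for large $m$. By (i) and the positivity of $\Delta$,
\begin{equation}\label{eq-positive}
\liminf_{m\to\infty}\ \inf\{\DD^m(x,y):x,y\in B_R,\ |x-y|\ge\delta\}>0\qquad\text{for all }R,\delta>0.
\end{equation}

\noindent\textit{Step 2: Convergence.}
Let $K_m(x)$ be the union of the dyadic cubes of $\CC_m$ that contain $x$. These $m$-boxes decrease in $m$, have $x$ in their interiors, and lie in $B_{2^{-m}}(x)$. Define
\[
D_\infty(x,y):=\sup_m\Delta(K_m(x),K_m(y)).
\]
If $(x_m,y_m)\to(x,y)$, then for each $l$ these pairs eventually lie in $K_l(x)\times K_l(y)$. Hence $\liminf_m\DD^m(x_m,y_m)\ge D_\infty(x,y)$. In the other direction, (i) gives, for all large $m$, a path $P_m^{x,y}$ from $B_{2^{-m}}(x)$ to $B_{2^{-m}}(y)$ with
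\begin{equation}\label{eq-recover}
\len(P_m^{x,y};\DD^m)\le D_\infty(x,y)+2/m .
\end{equation}
So $\DD^m\to D_\infty$ in the sense of Definition~\ref{def-lsc}. In particular, $D_\infty$ is lower semicontinuous.
\medskip

\noindent\textit{Step 3: The limit is a metric.}
The function $D_\infty$ is symmetric, and it vanishes exactly on the diagonal. Let $x,y,z$ be distinct points with $D_\infty(x,y)$ and $D_\infty(y,z)$ finite. For large $m$, the paths $P_m^{x,y}$ and $P_m^{y,z}$ stay in a fixed cube, have diameters bounded below, and both meet $B_{2^{-m}}(y)$. By (ii) and Lemma~\ref{lem-join}(b), the $\DD^m$-distance between them is $O(1/m)$. Thus
\[
\DD^m(B_{2^{-m}}(x),B_{2^{-m}}(z))\le D_\infty(x,y)+D_\infty(y,z)+O(1/m),
\]
and the triangle inequality follows from Step 2.
\medskip

\noindent\textit{Step 4: Fixed pairs of points.}
Fix $x\ne y$. We know that $D_\infty(x,y)\le\liminf_m\DD^m(x,y)$, which is a.s.\ finite by part (a). Fix $k$, and put $x':=x+2^{-k-1}e_1$ and $y':=y+2^{-k-1}e_1$. Let $V$ be a $0$-box that contains these four points. Use Lemma~\ref{lem-join}(b) to join $P_m^{x,y}$ to a shortest path in $V$ from $x$ to $x'$, and to one from $y$ to $y'$. By Lemma~\ref{lem-chain}(a), a.s.\ for all large $m$,
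\[
\DD^m(x,y)\le\Big(1+\frac Cm\Big)\Big(D_\infty(x,y)+\frac2m+\lambda_{n_m}^{-1}\sum_{v\in\{x,x',y,y'\}}\Omega^k_{n_m}(v)\Big).
\]
By~\eqref{eq-Omega}, the last term is small in probability when $k$ is large. Hence $\DD^m(x,y)\to D_\infty(x,y)$ in probability.
\end{proof}

\subsection{H\"older continuity, singular points, geodesics, and Weyl scaling}

We keep the notation of the previous proof. By Lemma~\ref{lem-G} and Fatou's lemma, the event $\mathcal G_{k,n_m}(R,\ep)$ occurs for infinitely many $m$ with probability at least $1-C2^{-k}$. These events increase with $k$. So almost surely, for all integers $R\ge1$ and rational $\ep>0$,
\begin{equation}\label{eq-io}
\text{for all large $k$, the event $\mathcal G_{k,n_m}(R,\ep)$ occurs for infinitely many $m$.}
\end{equation}
Given this, the proofs of parts (c) and (d) of Theorem~\ref{thm-properties} follow the planar ones in~\cite[Section 3.2]{Pfe21}, with cores in place of hashes.

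\begin{proof}[Proof of Theorem~\ref{thm-properties}(c) and (d)]
Let $R,\ep,k$ be as in~\eqref{eq-io}. Let $j\ge k$, $x\in B_R$ and $|x-y|>2^{1-j}$. Some cube $T\in\CC_j$ has $x$ in its interior, and then $y\notin3T$. For large $m$, the path $P_m^{x,y}$ starts in $T$ and leaves $3T$. By~\eqref{eq-cube} and~\eqref{eq-recover},
\begin{equation}\label{eq-lower}
D_\infty(x,y)\ge2^{-(\xi Q+\ep)j}e^{\xi h_j(x)} .
\end{equation}
By a union bound over $2^{-j}\Z^d$ and Lemma~\ref{lem-field}(a), a.s.\ $\sup_{B_R}|h_j|\le(\sqrt{2d}+\ep)j\log2$ for all large $j$. Taking the smallest admissible $j$ in~\eqref{eq-lower} proves (c). If $\alpha(x)>Q$ and $\ep$ is small, then the right side of~\eqref{eq-lower} is unbounded in $j$. So $x$ is singular.

Now let $x,y\in B_R$ both have thickness less than $Q$. For small $\ep$, the series $\sum_j2^{-(\xi Q-\ep)j}e^{\xi h_j(v)}$ converges for $v\in\{x,y\}$. By~\eqref{eq-cube}, the quantity
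\[
\lambda_n^{-1}\big(\Omega^k_n(x)+\Sigma^k_n(B_R)+\Omega^k_n(y)\big)
\]
is bounded along the values $n=n_m$ given by~\eqref{eq-io}. Lemma~\ref{lem-chain}(b) then shows that $D_\infty(x,y)<\infty$. Almost surely, Lebesgue-a.e.\ point has thickness $0$. Hence no point of thickness less than $Q$ is singular, and the singular set is null.

Finally, suppose that $Q<\gamma<\sqrt{2d}$. The Gaussian multiplicative chaos measure with parameter $\gamma$ a.s.\ has no atoms, charges every nonempty open set, and is carried by the points with $h_j(x)/(j\log2)\to\gamma$; see~\cite{Kah85,RV14}. All these points are singular, so the singular set is dense and uncountable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-properties}(a)]
Property (iii) and~\eqref{eq-recover} show that $D_\infty$-bounded sets are Euclidean bounded. A $D_\infty$-Cauchy sequence $(x_a)$ therefore has a Euclidean limit point $x$. By lower semicontinuity, $D_\infty(x_a,x)\le\limsup_bD_\infty(x_a,x_b)$, which tends to $0$. So $D_\infty$ is complete.

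Suppose that $D_\infty(x,y)<\infty$. The points that cut the paths $P_m^{x,y}$ into two halves of equal $\DD^m$-length have a Euclidean limit point $z$. By Definition~\ref{def-lsc}, $z$ is within $D_\infty$-distance $D_\infty(x,y)/2$ of both $x$ and $y$. A complete metric space with midpoints is geodesic, so any two points at finite distance are joined by a geodesic.

It remains to show that each nonsingular point $x$ is at finite distance from $0$. Take $y\ne x$ with $D_\infty(x,y)<\infty$. For large $m$, the paths $P_m^{x,y}$ lie in a fixed cube $B_R$ and have diameter at least $|x-y|/2$. Take $k$ as in~\eqref{eq-io}, with a rational $\ep<\theta$ and with $8\cdot2^{-k}\le|x-y|$. For infinitely many $m$, Lemma~\ref{lem-attach} gives a point $z_m\in P_m^{x,y}$ with
\[
\lambda_{n_m}^{-1}\Omega^k_{n_m}(z_m)\le6^d2^k\big(D_\infty(x,y)+2/m\big).
\]
Since $\alpha(0)=0$ a.s., the quantities $\lambda_{n_m}^{-1}\Omega^k_{n_m}(0)$ and $\lambda_{n_m}^{-1}\Sigma^k_{n_m}(B_R)$ are bounded along the same values of $m$. By Lemma~\ref{lem-chain}(b), so is $\DD^m(z_m,0)$, and hence so is $\DD^m(B_{2^{-m}}(x),0)$. Therefore $D_\infty(x,0)<\infty$.
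\end{proof}

The proof of Weyl scaling follows the outline of~\cite[Section 2.2]{Pfe21}, with Lemma~\ref{lem-join}(b) supplying the connections between consecutive pieces of a path.

\begin{proof}[Proof of Theorem~\ref{thm-properties}(b)]
Let $f$ be bounded and continuous, and let $\DD^{m,f}$ be the rescaled metric for the field $h_{n_m}+f$.

Suppose that $(x_m,y_m)\to(x,y)$ and that $\DD^{m,f}(x_m,y_m)$ tends to a finite limit $a$ along a subsequence. Take paths $P_m$ from $x_m$ to $y_m$ whose $\DD^{m,f}$-lengths tend to $a$. Parametrize them by $\DD^m$-length on intervals $[0,L_m]$, and extend them to be constant afterwards. The $L_m$ are bounded because $f$ is bounded. So the paths stay in a bounded set, and by~\eqref{eq-positive} they are equicontinuous in the Euclidean metric. Along a further subsequence, $L_m\to L$ and $P_m$ converges uniformly to a path $P$ from $x$ to $y$. By Definition~\ref{def-lsc}, $D_\infty(P(s),P(t))\le|s-t|$. Therefore
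\[
(e^{\xi f}\cdot D_\infty)(x,y)\le\int_0^Le^{\xi f(P(t))}dt=a.
\]

For the converse, let $x\ne y$, and let $P:[0,L]\to\R^d$ be a path from $x$ to $y$ parametrized by $D_\infty$-length. It is Euclidean continuous by (a) and (c). Take a partition $(t_i)$ of $[0,L]$ with mesh $\eta$, and put $z_i:=P(t_i)$. For each $i$ with $z_i\ne z_{i+1}$, consider the path $P_m^{z_i,z_{i+1}}$. Its $\DD^m$-length is at most $t_{i+1}-t_i+2/m$. By~\eqref{eq-positive}, for large $m$ we have $f\le f(z_i)+o_\eta(1)$ on this path, uniformly in $i$. By Lemma~\ref{lem-join}(b), consecutive paths can be connected at $\DD^m$-cost $O(1/m)$, and so at $\DD^{m,f}$-cost $O(1/m)$. It follows that
\[
\limsup_{m\to\infty}\DD^{m,f}(B_{2^{-m}}(x),B_{2^{-m}}(y))\le e^{o_\eta(1)}\sum_ie^{\xi f(z_i)}(t_{i+1}-t_i).
\]
Let $\eta\to0$ and take the infimum over $P$. The left side is then at most $(e^{\xi f}\cdot D_\infty)(x,y)$, which gives the second condition in Definition~\ref{def-lsc}.
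\end{proof}

\end{document}
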